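\documentclass[12pt]{article}
\usepackage{latexsym,amsfonts,amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ep}{\varepsilon}
\newcommand{\conv}{\mathop{\rm conv}}
\newcommand{\qed}{\hfill$\Box$\medskip}

\title{Saturation of $\ell_\infty^N$ and Pisier's Dichotomy Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every $n$-dimensional subspace of $\ell_\infty^N$ contains an
almost isometric copy of $\ell_\infty^k$, where $k$ is a power of $n/\log N$.
With bounded distortion, every exponent below $1/2$ can be reached, and no
exponent above it. In particular, an $n$-dimensional space whose cotype $q$
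constant is bounded embeds well in $\ell_\infty^N$ only if $N$ is exponential
in $n$. This solves the dichotomy problem posed by Pisier in 1981.
\end{abstract}

\section{Introduction}\label{intro}

A centrally symmetric convex body in $\R^n$ can be approximated, up to a factor
of $2$, by a polytope with exponentially many facets. In the language of normed
spaces, every $n$-dimensional space is $2$-isomorphic to a subspace of
$\ell_\infty^N$ with $N=5^n$. The Euclidean ball does need exponentially many
facets, while the cube has only $2n$. One may ask whether every substantial
saving is caused by a cube hidden in the body. By the Maurey--Pisier theorem
\cite{MP}, the absence of large, nearly cubic sections is expressed by finite
cotype. So the question is whether spaces of finite cotype always require
exponentially many coordinates. It was raised by Pisier \cite{P2} and is known
as his dichotomy problem.

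Figiel, Lindenstrauss and Milman \cite{FLM} showed that cotype $q$ forces
$\log N\ge cn^{2/q}$, which gives the answer for $q=2$. An argument of Maurey,
presented in \cite{P2}, gives $\log N\ge cn$ when the dual space has nontrivial
type, and thus covers $K$-convex spaces. Together with Pisier's logarithmic
bound on the $K$-convexity constant \cite{P1}, it yields
$$
\log N\ge c\,n/(\log n)^q
$$
for arbitrary spaces of cotype $q$. (In these estimates $c$ depends on the
relevant type or cotype data.) Cubic sections of dimension of order $\sqrt n$
were found by Figiel and Johnson \cite{FJ} when $n$ is proportional to $N$, and
by Bourgain \cite{B} when $n$ is a power of $N$. The dichotomy was established
for translation invariant spaces by Bourgain and Milman \cite{BM}, and for
generic subspaces by Mankiewicz and Szarek \cite{MS}. The recent preprint
\cite{O} shows that a space with the approximation property is $K$-convex if it
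and its dual both have finite cotype. It thereby covers one more class, from
which spaces with complemented copies of large $\ell_1^k$'s are excluded. As far
as we know, the general problem has remained open.

A natural plan would be to find a $K$-convex subspace of proportional dimension
and to apply Maurey's argument there. Milman \cite{M} asked whether finite
cotype guarantees such a subspace. Szarek and Tomczak-Jaegermann \cite{ST} showed
that it does not: they constructed spaces of finite cotype that are saturated
with any prescribed small space, for example with $\ell_1^k$.

In this paper we solve the dichotomy problem affirmatively, by proving a
saturation theorem for $\ell_\infty^N$ itself. The argument has two parallels in \cite{ST}.
There, the ball of a random quotient of an $\ell_1$-sum is the convex hull of
many blocks, and two devices show that some block survives. First, the hull of
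the other blocks is negligible, even after wasteful Euclidean estimates, because
their number enters only through its logarithm. Second, the blocks are decoupled
by passing to a subfamily free of mutual interactions
(\cite{ST}, Lemma~3.2). We work with an {\em arbitrary} quotient of
$\ell_1^N$. The generators are split into layers according to their length. The
long layers have few generators, which lets us pay for the failure of
$K$-convexity on each of them separately. Passing to a subfamily, now in order
to suppress interactions of all higher orders, makes the final distortion a
constant.

We rely on classical tools. These are Pisier's regular ellipsoids
\cite{P3}, Maurey's empirical method \cite{P2}, and the use of Bernstein's
inequality to bound Rademacher projections, which goes back to \cite{P1}.
Splitting generators into layers is familiar from entropy estimates for convex
hulls \cite{CKP}, and the effect of random restrictions on Walsh expansions is
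familiar from the analysis of Boolean functions \cite{LMN}. The main new object
is the weighted sum of layers (\ref{W}), which turns out to be covered by few
smaller copies of itself.

Section~\ref{results} states the results and discusses their sharpness.
Section~\ref{main} contains the main argument, and the theorems are deduced from
it in Section~\ref{cubes}. The Appendix gives a short proof of the version of
the Alon--Milman theorem that we use.

All spaces are real. The letters $c,C$, with or without indices, denote positive
universal constants from now on. We write $|\cdot|$ for the Euclidean norm on
$\R^n$, $D$ for its unit ball and $\#A$ for the cardinality of $A$. For a compact
convex symmetric set $V\subset\R^n$ we put $h_V(x)=\max_{y\in V}\langle
x,y\rangle$. This is a seminorm, and $h_{V+V'}=h_V+h_{V'}$. If $V$ is a body, its
Minkowski functional $\|\cdot\|_V$ is the norm dual to $h_V$. The least number of
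translates of $V'$ that cover $V$ is $\cN(V,V')$. The $\ep_i$ are independent
uniform signs. The cotype $q$ constant $C_q(X)$ is the best constant in
$$
\Big(\sum\|x_i\|^q\Big)^{1/q}\le C_q(X)\,\E\Big\|\sum\ep_ix_i\Big\| .
$$
A $K$-copy of $Y$ is a subspace that is $K$-isomorphic to $Y$.

\section{Description of results}\label{results}

We begin with the saturation theorem.

\begin{thm}\label{cube}
Let $E$ be an $n$-dimensional subspace of $\ell_\infty^N$, and assume that
$R:=n/\log(2N)\ge1$.

\noindent{\rm (i)} For every $\gamma\in(0,1/2)$, the space $E$ contains a
$(C/\gamma)$-copy of $\ell_\infty^k$ with
$$
k\ge c\,\gamma^{3/2}R^{1/2-\gamma}.
$$
{\rm (ii)} For every $\theta\in(0,1]$, the space $E$ contains a $(1+\theta)$-copy
of $\ell_\infty^k$ with $k=\lfloor R^{c\theta}\rfloor$.
\end{thm}

\noindent This answers Pisier's question, which can be phrased as follows.

\smallskip\noindent{\em Let $E_j\subset\ell_\infty^{N_j}$ satisfy
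$\dim E_j/\log N_j\to\infty$. Must the spaces $E_j$ contain uniformly isomorphic
copies of $\ell_\infty^{k_j}$, with $k_j\to\infty$?}

\smallskip
The hypothesis cannot be weakened, since $\ell_\infty^N$ has nearly Euclidean
subspaces of dimension $c\log N$. The exponent $1/2$ in (i) cannot be increased
either (cf.\ \cite{FJ}). Indeed, by Kashin's theorem \cite{K} there is an
$n$-dimensional $E\subset\ell_\infty^{2n}$ on which
$\|x\|_1\ge c\sqrt n\,|x|\ge c\sqrt n\,\|x\|_\infty$. Suppose that
$x_1,\dots,x_k\in E$ satisfy $\|x_i\|_\infty\ge1$ and
$\|\sum\pm x_i\|_\infty\le K$ for all signs. Summing over the coordinates gives
$ck\sqrt n\le\sum\|x_i\|_1\le2nK$. So $k\le CK\sqrt n$, whereas $R=n/\log(4n)$.

When $n$ is a power of $N$, the results of \cite{FJ,B} are slightly more precise
than (i). The point of Theorem~\ref{cube} is that only the ratio $R$ matters,
however slowly it grows. We do not determine the best $k$ as a function of the
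two variables $n$ and $N$.

A $K$-copy of $\ell_\infty^k$ is automatically $K$-complemented. By duality,
every $n$-dimensional quotient of $\ell_1^N$ therefore contains a well
complemented copy of $\ell_1^k$, with $k$ as above. Geometrically, a symmetric
polytope in $\R^n$ with $e^{o(n)}$ facets has nearly cubic sections of growing
dimension. One with $e^{o(n)}$ vertices has projections of growing dimension
that are close to cross-polytopes.

The next theorem is the cotype form of the dichotomy.

\begin{thm}\label{cotype}
Let $2\le q<\infty$, and let $X$ be an $n$-dimensional space that is
$K$-isomorphic to a subspace of $\ell_\infty^N$. Put $\Lambda=K\,C_q(X)$. Then
$$
\log(2N)\ \ge\ \frac{n}{\big(C\Lambda\log(2\Lambda)\big)^q}.
$$
\end{thm}

Thus a Banach space has finite cotype if and only if, for some $a>0$, each of its
finite dimensional subspaces $X$ needs $2N\ge e^{a\dim X}$ in order to embed in
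$\ell_\infty^N$ with distortion $2$. (The ``if'' part is immediate from
\cite{MP}.)

The estimate is sharp up to the factor $\log(2\Lambda)$ and the value of $C$. To
see this, let
\begin{equation}\label{Y}
Y_{r,h}=\ell_\infty^r(\ell_2^h).
\end{equation}
This space has dimension $rh$ and is $2$-isomorphic to a subspace of
$\ell_\infty^N$ with $N=r5^h$. Bounding the maximum over the $r$ summands by the
$\ell_q$-sum gives $C_q(Y_{r,h})\le Cr^{1/q}$. If $h\ge\log r$, then
$rh/\log(2N)\ge cr$.

Finally, the polynomial dependence in Theorem~\ref{cube} locates the dimension
at which $\ell_\infty^N$ becomes saturated with all $d$-dimensional spaces at
once.

\begin{thm}\label{universal}
Every subspace of $\ell_\infty^N$ of dimension at least $e^{Cd}\log(2N)$ contains
a $2$-copy of every $d$-dimensional normed space. On the other hand, if $d\ge C$
and $N\ge e^{Cd}$, then some subspace of $\ell_\infty^N$ of dimension at least
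$e^{cd}\log N$ contains no $2$-copy of $\ell_1^d$.
\end{thm}

The simultaneous saturations in \cite{ST} concern proportional subspaces of a
random space, and the copies found there are complemented. Here they need not be
complemented, but the ambient space is explicit and the subspaces may have
logarithmic dimension.

\section{The main argument}\label{main}

For a finite dimensional normed space $E$ and an integer $k\ge1$, let
$$
b(k)=b_E(k)=\min\Big\{\E\Big\|\sum_{i=1}^k\ep_ix_i\Big\|\ :\ x_i\in E,\
\frac1k\sum_{i=1}^k\|x_i\|=1\Big\}.
$$
Then $b(k)\ge1$, and for all $x_1,\dots,x_k\in E$ we have
\begin{equation}\label{b}
\frac{b(k)}k\sum_{i=1}^k\|x_i\|\le\E\Big\|\sum_{i=1}^k\ep_ix_i\Big\| .
\end{equation}
Moreover,
\begin{equation}\label{mult}
b(kl)\ge b(k)\,b(l).
\end{equation}
Indeed, split $kl$ vectors into $k$ groups of size $l$, and let $z_1,\dots,z_k$ be
the Rademacher sums over the groups. Multiplying the $z_a$ by new independent
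signs does not change their joint distribution. So (\ref{b}), applied twice,
gives
$$
\E\Big\|\sum_a z_a\Big\|\ge\frac{b(k)}k\sum_a\E\|z_a\|
\ge\frac{b(k)b(l)}{kl}\sum_i\|x_i\| .
$$

All the theorems will follow from the next statement.

\begin{prop}\label{tech}
There are universal constants $c_1\in(0,1)$ and $C_1\ge1$ with the following
property. If $E$ is an $n$-dimensional subspace of $\ell_\infty^N$,
$R=n/\log(2N)$ and $1\le k\le c_1R$, then
$$
b_E(k)\le C_1\,\frac{\log R}{\log(R/k)} .
$$
\end{prop}

\noindent{\em Proof.} We construct a convex body $W$ containing the dual unit ball
of $E$, and then proceed in three steps.

\smallskip
\noindent{\em I.} If $b(k)$ is large, random signed averages of elements of the
dual ball are small in the norm $\|\cdot\|_W$.

\noindent{\em II.} Consequently, each layer of $W$ is well approximated by a small
finite set.

\noindent{\em III.} These sets combine to cover $W$ by fewer than $2^n$ translates
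of $W/2$, which is impossible.

\smallskip
We use the following theorem of Pisier (\cite{P3}; see also \cite{P4},
Corollary~7.16, with $p=1$). {\em There is a universal constant $C_0\ge1$ such
that every symmetric convex body $B\subset\R^n$ admits a centered ellipsoid
$\mathcal E$ with}
\begin{equation}\label{regular}
\max\{\cN(B,t\mathcal E),\ \cN(\mathcal E,tB)\}\le\exp(C_0n/t)
\qquad\mbox{\em for all }t\ge1 .
\end{equation}

Identify $E$ with $\R^n$, and let $T_0\subset\R^n$ represent the restrictions to
$E$ of the coordinate functionals. Then $\#T_0\le N$, and the norm of $E$ is
$\|x\|=h_B(x)$, where $B=\conv(\pm T_0)$. We choose the identification so that
(\ref{regular}) holds with $\mathcal E=D$.

Set
$$
c_1=\frac1{1000C_0},\qquad \delta=\frac1{40C_0},\qquad m=\lfloor R/10\rfloor .
$$
Since $R/k\ge1000C_0$, we have $m\ge80C_0$ and $m/k\ge R/(20k)\ge\sqrt{R/k}>1$.
Let
\begin{equation}\label{L}
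L=\Big\lceil\frac{10\log m}{\log(m/k)}\Big\rceil,\qquad\mbox{so that}\qquad
(k/m)^{L/2}\le m^{-5}.
\end{equation}
Then $10\le L\le22\log R/\log(R/k)$, and it is enough to prove that
\begin{equation}\label{goal}
b(k)\le128L .
\end{equation}
For $j\ge0$ put $m_j=m^{2^j}$ and $k_j=k^{2^j}$.

We now define the layers. Let $J$ be the least integer $j\ge1$ for which
$B\subset2m_{j+1}D$, and put $T_J=\{0\}$. For $1\le j<J$, cover $B$ by
$\cN(B,m_{j+1}D)$ translates of $m_{j+1}D$, and choose a point of $B$ in each of
them. This gives a set $T_j\subset B$. For all $1\le j\le J$ we then have
$$
B\subset T_j+2m_{j+1}D .
$$
For $y\in B$, fix $\pi_j(y)\in T_j$ with $|y-\pi_j(y)|\le2m_{j+1}$. For $0\le j<J$,
define
$$
S_j=\{\pm(y-\pi_{j+1}(y)):y\in T_j\},\qquad V_j=\conv S_j .
$$
Since $m_{j+2}=m_j^4$,
\begin{equation}\label{radius}
V_j\subset2B\cap2m_j^4D .
\end{equation}
Next, $T_j\subset V_j+T_{j+1}$ for each $j<J$, and hence $T_0\subset\sum_{j<J}V_j$.
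This sum is convex and symmetric, so
\begin{equation}\label{layers}
B\subset\sum_{j<J}V_j,\qquad\mbox{that is,}\qquad\|x\|\le\sum_{j<J}h_{V_j}(x).
\end{equation}
If $1\le j<J$, then $\cN(B,m_{j+1}D)\ge2$ by the choice of $J$. Therefore
$\#S_j\le2\,\cN(B,m_{j+1}D)\le\cN(B,m_{j+1}D)^2$, and (\ref{regular}) gives
\begin{equation}\label{card}
\log\#S_0\le\log(2N),\qquad\log\#S_j\le2C_0n/m_j^2\quad(1\le j<J).
\end{equation}
Finally, let
\begin{equation}\label{W}
W=\delta D+\sum_{j<J}4^jV_j .
\end{equation}
This is a symmetric convex body, and $B\subset W$ by (\ref{layers}).

\bigskip
\noindent{\em Step I. Decoupling a family of generators.} We shall prove that, if
$0\le i<J$, $M=m_i$ and $y_1,\dots,y_M\in2B$, then
\begin{equation}\label{type}
\E\Big\|\sum_{l=1}^M\ep_ly_l\Big\|_W\le\frac{8LM}{b(k_i)} .
\end{equation}

For each $\ep\in\{-1,1\}^M$, choose $\Phi(\ep)\in\R^n$ with
$$
h_W(\Phi(\ep))\le1,\qquad
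\Big\langle\Phi(\ep),\sum_l\ep_ly_l\Big\rangle=\Big\|\sum_l\ep_ly_l\Big\|_W .
$$
Since $h_W=\delta|\cdot|+\sum4^jh_{V_j}$, we have
\begin{equation}\label{Phi}
\max_\ep|\Phi(\ep)|\le40C_0,\qquad\max_\ep h_{V_j}(\Phi(\ep))\le4^{-j}.
\end{equation}
Write $\Phi(\ep)=\sum_A\widehat\Phi(A)\ep_A$, where $A$ runs over the subsets of
$\{1,\dots,M\}$ and $\ep_A=\prod_{l\in A}\ep_l$. Put $x_l=\widehat\Phi(\{l\})$. Then
\begin{equation}\label{dual}
\E\Big\|\sum_l\ep_ly_l\Big\|_W=\sum_l\langle x_l,y_l\rangle\le2\sum_l\|x_l\| .
\end{equation}

We want to apply (\ref{b}) to the vectors $x_l$, and for this we must separate the
linear part of $\Phi$ from the rest. The coefficient $\widehat\Phi(A)$ can be
viewed as an interaction among the indices in $A$. The next lemma, which loosely
resembles Lemma~3.2 of \cite{ST}, exploits the fact that on a random subfamily
the interactions of high order almost vanish.

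\begin{lemma}\label{decouple}
Let $\Phi:\{-1,1\}^M\to\R^n$ and $x_l=\widehat\Phi(\{l\})$. Let $I$ be a uniformly
distributed $s$-element subset of $\{1,\dots,M\}$, independent of the signs. If
$V\subset\lambda D$ is compact, convex and symmetric, then for every integer
$\nu\ge1$,
$$
\E\,h_V\Big(\sum_{l\in I}\ep_lx_l\Big)\le
\nu\Big(\max h_V(\Phi)+\lambda\,(s/M)^{\nu/2}\max|\Phi|\Big).
$$
\end{lemma}

\noindent{\em Proof.} For $t\in[-1,1]$ consider the random vectors
$$
F(t)=\sum_{A\subset I}t^{\#A}\widehat\Phi(A)\ep_A,\qquad
P(t)=\sum_{A\subset I,\ \#A\le\nu}t^{\#A}\widehat\Phi(A)\ep_A .
$$
The vector $F(t)$ is the value of the multi-affine extension of $\Phi$ at the point
$(t\ep_l1_{l\in I})_l$ of $[-1,1]^M$. It is thus a convex combination of values of
$\Phi$, and so $h_V(F(t))\le\max h_V(\Phi)$. We have
$\pp(A\subset I)\le(s/M)^{\#A}$, so orthogonality of the $\ep_A$ gives
$$
\E|F(t)-P(t)|^2\le\sum_{\#A>\nu}(s/M)^{\#A}|\widehat\Phi(A)|^2
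\le(s/M)^\nu\max|\Phi|^2 .
$$
As $h_V\le\lambda|\cdot|$, it follows that for all $t\in[-1,1]$,
$$
\E\,h_V(P(t))\le\Gamma:=\max h_V(\Phi)+\lambda(s/M)^{\nu/2}\max|\Phi| .
$$
Note that $P'(0)=\sum_{l\in I}\ep_lx_l$. Choose $v=v(I,\ep)\in V$ such that
$\langle P'(0),v\rangle=h_V(P'(0))$. Then $p(t)=\E\langle P(t),v\rangle$ is a real
polynomial of degree at most $\nu$, and $|p|\le\Gamma$ on $[-1,1]$. By Bernstein's
inequality, $\E\,h_V(P'(0))=p'(0)\le\nu\Gamma$.\qed

We return to the proof of (\ref{type}). Apply the lemma to each layer $V_j$, with
$s=k_i$, $\lambda=2m_j^4$ and $\nu=2^jL$. Since $k_i/m_i\le k/m$, (\ref{L}) gives
$(s/M)^{\nu/2}\le m_j^{-5}$. By (\ref{Phi}), therefore,
$$
\lambda(s/M)^{\nu/2}\max|\Phi|\le\frac{80C_0}{m_j}\le m^{1-2^j}\le4^{-j},
$$
where we used $m\ge80C_0\ge4$ and $2^j-1\ge j$. Hence
$$
\E\,h_{V_j}\Big(\sum_{l\in I}\ep_lx_l\Big)\le2^jL\cdot2\cdot4^{-j}=2^{1-j}L .
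$$
Summing over $j$ and using (\ref{layers}), we obtain
$\E\|\sum_{l\in I}\ep_lx_l\|\le4L$. Now apply (\ref{b}) for each fixed $I$, and
average over $I$:
$$
\frac1M\sum_{l=1}^M\|x_l\|=\E\,\frac1{k_i}\sum_{l\in I}\|x_l\|\le\frac{4L}{b(k_i)} .
$$
Together with (\ref{dual}), this proves (\ref{type}).

\bigskip
\noindent{\em Step II. Approximating one layer.} Fix $0\le i<J$, and let $M=m_i$.
Let $\mathcal A_i$ be the set of averages of $M$ elements of $S_i$, with
repetitions allowed. Thus $\#\mathcal A_i\le(\#S_i)^{m_i}$. We claim that
\begin{equation}\label{maurey}
V_i\subset\mathcal A_i+\frac{16L}{b(k_i)}\,W .
\end{equation}
This is Maurey's argument. Given $v\in V_i$, let $Y_l,Y_l'$, $1\le l\le M$, be
independent identically distributed random elements of $S_i$ with mean $v$. By
Jensen's inequality and symmetry,
$$
\E\Big\|\frac1M\sum_lY_l-v\Big\|_W\le\frac1M\E\Big\|\sum_l\ep_l(Y_l-Y_l')\Big\|_W
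\le\frac2M\E\Big\|\sum_l\ep_lY_l\Big\|_W .
$$
Since $S_i\subset2B$ by (\ref{radius}), we can apply (\ref{type}) conditionally on
the $Y_l$. The right hand side is then at most $16L/b(k_i)$. Some realization of
$M^{-1}\sum Y_l$ is therefore within this distance of $v$, as claimed.

\bigskip
\noindent{\em Step III. Counting the translates.} Suppose that (\ref{goal}) fails,
so that $b:=b(k)>128L$. By (\ref{mult}), $b(k_i)\ge b^{2^i}\ge b^{i+1}$. Consequently
$$
\sum_{i<J}4^i\,\frac{16L}{b(k_i)}\le\frac{16L}{b-4}\le\frac{32L}b<\frac14 .
$$
Put $\mathcal A=\sum_{i<J}4^i\mathcal A_i$. Adding the inclusions (\ref{maurey}) with
weights $4^i$, and using the convexity of $W$, we get
\begin{equation}\label{cover1}
\sum_{i<J}4^iV_i\subset\mathcal A+\tfrac14W .
\end{equation}
By (\ref{card}) and the choice of $m$,
$$
\log\#\mathcal A\le m\log(2N)+2C_0n\sum_{i\ge1}\frac1{m_i}
\le\frac n{10}+\frac{4C_0n}{m^2}\le\frac n5 .
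$$
It remains to cover the Euclidean summand of $W$. By (\ref{regular}) with
$t=10C_0$, there is a set $\mathcal A'$ with $\#\mathcal A'\le e^{n/10}$ and
$D\subset\mathcal A'+10C_0B$. Thus
\begin{equation}\label{cover2}
\delta D\subset\delta\mathcal A'+\tfrac14B\subset\delta\mathcal A'+\tfrac14W .
\end{equation}
Adding (\ref{cover1}) and (\ref{cover2}), we see that $W$ is covered by at most
$e^{3n/10}$ translates of $\frac12W$. Comparison of volumes shows that at least
$2^n$ translates are needed. Since $e^{3/10}<2$, this is a contradiction. So
(\ref{goal}) holds, and Proposition~\ref{tech} is proved.\qed

\noindent{\bf Remark.} The usual factor $\log n$ disappears for the following
reason. The cost of isolating the linear part on the layer $V_j$ is only
logarithmic in its radius, and the weight $4^j$ pays for it. In return, that layer
has so few generators that we can afford samples of size $m_j$, and these gain
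the factor $b^{2^j}$. The number $N$ enters only in counting the shortest layer
$V_0$.

\section{Cubes, cotype and universality}\label{cubes}

To pass from Rademacher averages to copies of $\ell_\infty^k$, we use the theorem
of Alon and Milman \cite{AM} in the following form. A proof is given in the
Appendix.

\begin{lemma}\label{AM}
Let $x_1,\dots,x_s$ be unit vectors in a normed space, and let
$a=\E\|\sum\ep_ix_i\|$. There is a set $\sigma\subset\{1,\dots,s\}$ with
$\#\sigma\ge\sqrt s/(64a)$ such that, for all scalars $\alpha_i$,
$$
\frac12\max_{i\in\sigma}|\alpha_i|\le\Big\|\sum_{i\in\sigma}\alpha_ix_i\Big\|
\le40a\max_{i\in\sigma}|\alpha_i| .
$$
\end{lemma}

\noindent{\em Proof of Theorem~\ref{cube}.} (i) Let
$k'=\lfloor c_1R^{1-2\gamma}\rfloor$. If $k'=0$, a one-dimensional subspace will do,
provided that $c\le\sqrt{c_1}$. Otherwise $k'\ge c_1R^{1-2\gamma}/2$ and
$\log(R/k')\ge2\gamma\log R>0$. Proposition~\ref{tech} then gives
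$b:=b(k')\le C_1/(2\gamma)$.

Take vectors $x_1,\dots,x_{k'}$ that attain $b(k')$. Each has norm at most $b$, and
their norms add up to $k'$. Hence at least $k'/(2b)$ of them have norm at least
$1/2$. After normalization, these vectors have Rademacher average at most $2b$,
by the contraction principle. Lemma~\ref{AM} yields a $160b$-copy of
$\ell_\infty^k$ with
$$
k\ge\frac1{128b}\sqrt{\frac{k'}{2b}}\ge c\,\gamma^{3/2}R^{1/2-\gamma}.
$$

(ii) We use James's blocking argument \cite{J}. Let $\beta(s)$ be the minimum of
$\max_\pm\|\sum_{i\le s}\pm x_i\|$ over unit vectors $x_i\in E$. By convexity, the
minimum does not change if we allow all vectors of norm at least $1$. Choosing
signs first within groups, and then for the groups, shows that
$\beta(ss')\ge\beta(s)\beta(s')$.

By (i) with $\gamma=1/4$, there are universal constants $K\ge2$ and $R_0$ such that,
for $R\ge R_0$, the space $E$ contains a $K$-copy of $\ell_\infty^k$ with
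$k\ge R^{1/5}$. Let $\eta=\theta/3$, let $t=\lceil\log K/\log(1+\eta)\rceil\le
C/\theta$, and let $s=\lfloor R^{1/(5t)}\rfloor$. Then
$\beta(s)^t\le\beta(s^t)\le K$, and so $\beta(s)\le1+\eta$.

Take unit vectors $x_1,\dots,x_s$ that attain $\beta(s)$. By convexity,
$\|\sum\alpha_ix_i\|\le(1+\eta)\max|\alpha_i|$. If, say, $\alpha_1=\max|\alpha_i|=1$,
then
$$
\Big\|\sum\alpha_ix_i\Big\|\ge2\|x_1\|-\Big\|x_1-\sum_{i>1}\alpha_ix_i\Big\|\ge1-\eta .
$$
Since $(1+\eta)/(1-\eta)\le1+\theta$, these vectors span a $(1+\theta)$-copy of
$\ell_\infty^s$. For small enough $c$ we have $s\ge\lfloor R^{c\theta}\rfloor$.
Decreasing $c$ further, we also have $\lfloor R^{c\theta}\rfloor=1$ whenever
$1\le R<R_0$.\qed

\noindent{\em Proof of Theorem~\ref{cotype}.} Let $E\subset\ell_\infty^N$ be
$K$-isomorphic to $X$. Then $C_q(E)\le\Lambda$, and hence
$k^{1/q}\le\Lambda\,b_E(k)$ for every $k$. Put
$$
R=n/\log(2N),\qquad\rho=R^{1/q},\qquad k=\lfloor c_12^{-q}R\rfloor .
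$$
We must show that $\rho\le C\Lambda\log(2\Lambda)$. If $k=0$, then $\rho\le2/c_1$,
which suffices because $\Lambda\ge1$. Otherwise $k^{1/q}\ge c_1\rho/4$ and
$\log(R/k)\ge q\log2$. Proposition~\ref{tech} gives $b_E(k)\le C_1\log_2\rho$.
Therefore
$$
\rho\le(4C_1/c_1)\,\Lambda\log_2\rho,
$$
and the required bound follows.\qed

\noindent{\em Proof of Theorem~\ref{universal}.} A $1/4$-net in the dual unit sphere
shows that every $d$-dimensional space is $4/3$-isomorphic to a subspace of
$\ell_\infty^{9^d}$. If $R\ge e^{Cd}$ with $C$ large enough, then
Theorem~\ref{cube}(ii) with $\theta=1/2$ provides a $3/2$-copy of
$\ell_\infty^{9^d}$. This proves the first assertion.

For the second, consider the space $Y_{r,h}$ of (\ref{Y}) with
$r=\lceil e^{2cd}\rceil$ and $h=\lfloor\log_5\sqrt N\rfloor$. If $c$ is small and $C$
is large, then $r\le\sqrt N$ and $rh\ge e^{cd}\log N$. So $\ell_\infty^N$ contains a
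$2$-copy $E$ of $Y_{r,h}$, and $E$ has the required dimension.

The space $Y_{r,h}$ is $e$-isomorphic to $\ell_p^r(\ell_2^h)$ with $p=2+\log r$. The
type $2$ constant of $E$ is therefore at most $C_2\sqrt{2+\log r}$, with $C_2$
universal. The type $2$ constant of $\ell_1^d$ is at least $\sqrt d$. If $E$ contained
a $2$-copy of $\ell_1^d$, we would have $d\le4C_2^2(3+2cd)$. This is false when $c$ is
small and $d$ is large.\qed

\section{Appendix}

\noindent{\em Proof of Lemma~\ref{AM}.} We follow Talagrand's approach \cite{T}. All
suprema below are over $y$ in the dual unit ball. Put $w=\sup_y\sum_i|y(x_i)|$. The
Cauchy--Schwarz and Khintchine inequalities give $1\le w\le\sqrt{2s}\,a$; also
$a\ge1$. Let $p=1/(16w)$, so that
$$
\tfrac38\,ps\ge\sqrt s/(64a).
$$
If $ps<1$, a singleton has the required properties. Assume that $ps\ge1$.

Let $\xi_1,\dots,\xi_s$ be independent $\{0,1\}$-valued variables with mean $p$, and
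let $Q=\sup_y\sum_i\xi_i|y(x_i)|$. We use symmetrization, followed by the comparison
inequality
$$
\E\sup_{u\in U}\Big|\sum\ep_i|u_i|\Big|\le2\,\E\sup_{u\in U}\Big|\sum\ep_iu_i\Big| ,
$$
which holds for every bounded $U\subset\R^s$ (\cite{LT}, Theorem~4.12). This gives
$$
\E Q\le pw+2\,\E\sup_y\Big|\sum_i\ep_i\xi_i|y(x_i)|\Big|
\le pw+4\,\E\Big\|\sum_i\ep_i\xi_ix_i\Big\|\le5a .
$$
Hence the event $\Omega_0=\{Q>40a\}$ has probability at most $1/8$.

Choose norm one functionals $y_i$ with $y_i(x_i)=1$, and let
$$
\sigma=\Big\{i:\ \xi_i=1,\ \sum_{l\ne i}\xi_l|y_i(x_l)|\le\tfrac12\Big\}.
$$
For each $i$, the sum appearing here is independent of $\xi_i$ and has mean at most
$pw=1/16$. By Markov's inequality, $\E\,\#\sigma\ge\frac78ps$. Also
$\E(\#\sigma)^2\le ps+(ps)^2\le2(ps)^2$, so the Cauchy--Schwarz inequality gives
$\E(\#\sigma\,1_{\Omega_0})\le\frac12ps$. Thus some outcome outside $\Omega_0$ satisfies
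$\#\sigma\ge\frac38ps$.

For this outcome, the upper estimate in the lemma follows from $Q\le40a$. The lower
estimate follows by applying $y_i$, where $i\in\sigma$ is an index at which
$|\alpha_i|$ is largest.\qed

\end{document}
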